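\documentclass[11pt]{article}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{algorithmic}
\usepackage{algorithm}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\lin}{span}
\newcommand{\card}[1]{\lvert {#1} \rvert}
\newcommand{\order}[1]{\mathrm{O}({#1})}
\newcommand{\setdef}[2]{\{{#1} : {#2}\}}

\title{Recognizing Cohen--Macaulay Complexes\\
  from their Vertex-Facet Incidences\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We show that $\order{n\cdot m^3}$ arithmetic operations suffice to
  decide from its vertex-facet incidences whether a simplicial complex
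  is Cohen--Macaulay over a given field, and to compute its $f$-vector
  if it is. Here $n$ counts the vertices, $m$ counts the facets, and
  the dimension is arbitrary. The algorithm is deterministic and runs
  in polynomial time in the bit model, in every characteristic. The
  earlier tests known to us have polynomial bounds only in fixed
  dimension. We also obtain polynomial time algorithms for recognizing
  homology spheres, homology manifolds, and sequentially
  Cohen--Macaulay complexes, for listing the minimal non-faces of a
  Cohen--Macaulay complex, and for deciding whether a monomial ideal
  has a linear resolution.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Let $\Delta$ be a finite simplicial complex with $n$ vertices and $m$
facets (maximal faces), and let $\K$ be a field. The \emph{link} of a
face~$\sigma$ is the complex
$\lk\sigma:=\setdef{\tau}{\tau\cap\sigma=\varnothing,\
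\tau\cup\sigma\in\Delta}$. One calls $\Delta$ \emph{Cohen--Macaulay}
over~$\K$ if
\begin{equation}
  \label{eq:reisner}
  \widetilde H_i(\lk\sigma;\K)=0
  \qquad\text{for all $\sigma\in\Delta$ and all $i<\dim\lk\sigma$,}
\end{equation}
the case $\sigma=\varnothing$ included. By Reisner's
theorem~\cite{Rei76}, this holds if and only if the face ring
$\K[\Delta]$ is a Cohen--Macaulay ring. The property depends on~$\K$
only through its characteristic. Examples are triangulated spheres and
balls, matroid complexes, and all pure shellable complexes.

By the \emph{Cohen--Macaulay recognition problem} we mean the task of
deciding~\eqref{eq:reisner} from the characteristic of~$\K$ and a
vertex-facet incidence matrix of~$\Delta$, that is, from a list of the
facets. In fixed dimension one can evaluate~\eqref{eq:reisner}
directly. If the dimension is part of the input, there are two
obstacles. First, there are too many links. One may restrict attention
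to faces that are intersections of facets, but already the boundary of
a simplex has $2^m-1$ of these. Second, a single link may have
exponentially many faces. As far as we know, the complexity of the
problem has remained open. We prove that it can be solved in
polynomial time (Theorem~\ref{thm:main}).

The neighboring problems in the collection of Kaibel and
Pfetsch~\cite{KaiP03} have turned out to be hard. For complexes given
by their facets, Roune and S\'aenz-de-Cabez\'on~\cite{RouS13} proved
that computing the Euler characteristic is \#P-hard, and Adamaszek and
Stacho~\cite{AdaS16} proved that computing homology is NP-hard.
Shellability is NP-complete by a theorem of Goaoc, Pat\'ak,
Pat\'akov\'a, Tancer, and Wagner~\cite{GoaPPTW19}, and
Woodroofe~\cite{Woo26} recently showed the same for partitionability.

Several tests for the Cohen--Macaulay property avoid homology.
Garsia~\cite{Gar80} gave one for ranked posets that uses linear algebra
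on vectors indexed by the facets; it runs through all faces, however.
Herzog and Moradi~\cite{HerM20} compare the number of facets with the
length of a quotient of~$\K[\Delta]$; this length is at least~$d!$ for
facets of cardinality~$d$. Daleo and Hauenstein~\cite{DalH16} test
complex projective schemes numerically, using Hilbert functions of
general linear sections.

Our method resembles the algorithm of Kaibel and
Pfetsch~\cite{KaiP02} for the face lattice of a polytope. They derive a
closure map from the incidences and represent each closed set by a
greedily chosen \emph{canonical spanning set}. Prefixes of canonical
objects are canonical again, so that these objects form a tree without
superfluous nodes. We use a different closure map, which
acts on multisets of vertices. Its tree has exactly $m$ nodes, however
many faces~$\Delta$ has. The sum of the depths of these nodes decides
whether $\Delta$ is Cohen--Macaulay, and if so, the sizes of the levels
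form the $h$-vector of~$\Delta$.

Our two main ingredients are classical. For our closure map, growing the
tree amounts to the algorithm of M\"oller and Buchberger~\cite{MolB82}
for the standard monomials of a finite point set. The determinant
argument behind the criterion is that of Saito~\cite{Sai80}; Billera
and Rose~\cite{BilR92} brought freeness questions of this kind to
modules of piecewise polynomials. In geometric terms, the criterion is
a relative of the fact that a curve is arithmetically Cohen--Macaulay
exactly if its genus attains the Castelnuovo bound computed from a
hyperplane section. Our contribution is to combine these tools into a
polynomial time algorithm, and to extend it as described next.

The algorithm yields the $f$-vector of a simplicial or simple polytope
from its incidences. In~\cite[Problem~14]{KaiP03} this is noted to be
possible if a shelling or a partition is supplied in addition; we need
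neither. A variant lists the minimal non-faces of a Cohen--Macaulay
complex in polynomial time. Boros et al.~\cite{BorCEHIK00} achieved
this for complexes that come with a shelling. For arbitrary complexes
the task is hypergraph dualization, which has quasi-polynomial
algorithms~\cite{ElbGR26}, but no output-polynomial one unless the
Exponential Time Hypothesis fails~\cite{KobKW26}. Finally, we can
decide in polynomial time whether a monomial ideal has a linear
resolution. For quadratic ideals this follows from Fr\"oberg's
characterization by chordal graphs~\cite{Fro90}; we need no bound on
the degree.

Section~\ref{subsec:outline} outlines the algorithm.
Sections~\ref{subsec:clos} and~\ref{subsec:tree} supply its
subroutines, Section~\ref{subsec:crit} proves the criterion, and
Section~\ref{subsec:analysis} puts the parts together. We then treat
all characteristics at once (Section~\ref{subsec:Z}), spheres and
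manifolds (Section~\ref{subsec:mani}), relative and non-pure complexes
(Section~\ref{subsec:rel}), minimal non-faces
(Section~\ref{subsec:nonfaces}), and monomial ideals
(Section~\ref{subsec:ideals}).

Stanley's book~\cite{Sta96} is our reference for face rings and
Cohen--Macaulay modules, and Schrijver's book~\cite{Sch86} for the
complexity of linear algebra. Bounds stated in \emph{steps} charge one
unit for each arithmetic operation or comparison. \emph{Polynomial
time} always means deterministic polynomial time in the bit model.

\section{The Algorithm}
\label{sec:algo}

Let $V=\{1,\dots,n\}$ be the vertex set and $F_1,\dots,F_m$ the facets
of~$\Delta$, where each vertex lies in some facet. Cohen--Macaulay
complexes are pure, so we assume that all facets have the same
cardinality $d\geq 1$. A face of cardinality $d-1$ is a \emph{ridge}.
Let $r$ be the number of ridges, and let $c_\rho$ be the number of
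facets containing the ridge~$\rho$. We put
\[
  \delta:=d\cdot m-r=\sum_{\rho}(c_\rho-1).
\]
The \emph{$h$-vector} $(h_0,\dots,h_d)$ of~$\Delta$ is defined by
\begin{equation}
  \label{eq:h}
  h(z)=\sum_{i=0}^d h_iz^i
  :=\sum_{\sigma\in\Delta}z^{\card\sigma}(1-z)^{d-\card\sigma}.
\end{equation}
From this one reads off
\begin{equation}
  \label{eq:hvalues}
  h_0=1,\qquad h_1=n-d,\qquad h(1)=m,\qquad h'(1)=\delta.
\end{equation}
The number of faces of cardinality~$j$ is
$f_{j-1}=\sum_{i\leq j}\binom{d-i}{j-i}h_i$.

After enlarging~$\K$ if necessary, we fix distinct elements
$t_1,\dots,t_n\in\K$. Any choice will do. For a facet~$F$ and a
vertex~$v$ let
\[
  p_F(v):=\prod_{w\in V\setminus F}(t_v-t_w).
\]
This is nonzero if and only if $v\in F$. Thus $(p_F(v))$ is a weighted
incidence matrix. To a monomial $g=x_{v_1}\cdots x_{v_i}$ in the
variables $x_1,\dots,x_n$ (repetitions are allowed) we assign the
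vector
\[
  e(g):=\bigl(p_{F_j}(v_1)\cdots p_{F_j}(v_i)\bigr)_{j=1,\dots,m}\in\K^m.
\]
In particular, $e(1)$ is the all-ones vector, and $e(gg')$ is the
componentwise product of $e(g)$ and~$e(g')$. The \emph{closure} of a
set~$G$ of monomials is
\[
  \cl(G):=\setdef{g}{e(g)\in\lin e(G)}.
\]
We call $G$ \emph{spanning} if $\cl(G)$ contains all monomials.

For $\sigma\subseteq V$ write $x^\sigma:=\prod_{v\in\sigma}x_v$. The
vector $e(x^{F_j})$ is a nonzero multiple of the $j$-th unit vector.
Hence $G$ is spanning if and only if $e(G)$ spans~$\K^m$, and the
inclusion minimal spanning sets are those that $e$ maps bijectively to
a basis of~$\K^m$. The \emph{weight} of such a set is the sum of the
degrees of its $m$ elements. Let $\omega$ be the smallest weight of a
minimal spanning set.

\subsection{An Outline of the Algorithm}
\label{subsec:outline}

The algorithm computes the two numbers $\delta$ and~$\omega$ and
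compares them. We will see in Section~\ref{subsec:crit} that always
$\omega\geq\delta$, with equality precisely if $\Delta$ is
Cohen--Macaulay.

As an example, take the M\"obius strip with facets $\{i,i+1,i+2\}$,
$i\in\Z/5\Z$. It has ten edges, so $\delta=15-10=5$. Each $p_F(v)$ is
the value at~$t_v$ of a monic quadratic polynomial that depends only
on~$F$. Therefore $e(1),e(x_1),\dots,e(x_5)$ span a space of dimension
at most three, and $\omega\geq 0+1+1+2+2>\delta$. Indeed, the strip has
nonzero first homology.

To find~$\omega$, one could scan all monomials by increasing degree and
keep each one that is not in the closure of those kept before. This
would take exponential time. However, if a monomial is rejected, then
so are all of its multiples. It therefore suffices to try extensions of
accepted monomials by a single variable, and there are at most
$n\cdot m$ of those (Section~\ref{subsec:tree}). Each trial takes
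$\order{m^2}$ steps (Section~\ref{subsec:clos}).

\subsection{Computing Closures}
\label{subsec:clos}

The $h$-vector of a Cohen--Macaulay complex is nonnegative (this is
well known and is also part of Lemma~\ref{lem:crit}).
By~\eqref{eq:hvalues}, we can thus reject~$\Delta$ at once if
$n-d\geq m$. Otherwise each $p_F(v)$ has fewer than~$m$ factors, and
all vectors $e(x_v)$ are obtained in $\order{n\cdot m^2}$ steps.

The number~$\delta$ counts the pairs $(j,v)$ for which
$F_j\setminus F_i=\{v\}$ holds for some $i<j$. Indeed, such a pair is
an occurrence of the ridge $F_j\setminus\{v\}$ in a facet other than
the first facet containing it. Comparing all pairs of facets hence
yields~$\delta$ in $\order{n\cdot m^2}$ steps.

For the growing set~$G$ of accepted monomials we maintain a basis of
$\lin e(G)$ in echelon form. To test whether $g\in\cl(G)$, we reduce
$e(g)$ by the at most $m$ basis vectors. If the remainder is nonzero,
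it becomes the basis vector that accounts for~$g$.

\begin{lemma}
  \label{lem:clos}
  If $n-d<m$, then $\delta$ and $e(x_1),\dots,e(x_n)$ can be computed
  in $\order{n\cdot m^2}$ steps. Given $e(g)$, testing whether
  $g\in\cl(G)$ and adding $g$ to~$G$ take $\order{m^2}$ steps.
\end{lemma}

\subsection{Growing the Canonical Spanning Set}
\label{subsec:tree}

We write a monomial as the weakly increasing word of the indices of its
variables. Let $\prec$ order these words first by length and then as in
a dictionary. For $g\neq g'$ of equal degree, $g\prec g'$ means that
the first variable whose exponents in $g$ and~$g'$ differ has the
larger exponent in~$g$. Consequently, $g\prec g'$ implies
$x_vg\prec x_vg'$ for every~$v$. The \emph{canonical spanning set} is
\[
  C:=\bigl\{g : g\notin\cl(\setdef{g'}{g'\prec g})\bigr\}.
\]
The vectors $e(g)$, $g\in C$, are linearly independent, and induction
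along~$\prec$ gives
\begin{equation}
  \label{eq:greedy}
  \cl(\setdef{g'}{g'\prec g})=\cl(\setdef{g'\in C}{g'\prec g})
  \qquad\text{for all $g$.}
\end{equation}

Let $W_i\subseteq\K^m$ be spanned by the vectors $e(g)$ with
$\deg g\leq i$. By~\eqref{eq:greedy}, exactly $\dim W_i$ elements
of~$C$ have degree at most~$i$. Since $W_d=\K^m$, the set $C$ is a
minimal spanning set, and its elements have degree at most~$d$. Any
minimal spanning set has at most $\dim W_i$ elements of degree at
most~$i$. Its weight is the sum, over all $i\geq0$, of the number of
its elements of degree larger than~$i$. Hence $C$ has the smallest
possible weight, and
\begin{equation}
  \label{eq:omega}
  \omega=\sum_{g\in C}\deg g=\sum_{i=0}^{d-1}(m-\dim W_i).
\end{equation}

Suppose that $g\notin C$, say $e(g)=\sum_{g'\prec g}\lambda_{g'}e(g')$.
Componentwise multiplication by $e(x_v)$ gives
$e(x_vg)=\sum_{g'\prec g}\lambda_{g'}e(x_vg')$, and thus
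$x_vg\notin C$. So $C$ contains all divisors of its elements, and in
particular all their prefixes. Call $gx_v$ a \emph{child} of~$g$ if $v$
is at least as large as every index occurring in~$g$. Then $C$ is a
tree with root~$1$: each of its other elements is a child of exactly
one element of~$C$.

We explore this tree by breadth-first search, examining the children of
each accepted monomial by increasing~$v$. If $g\prec g'$, then all
children of~$g$ precede all children of~$g'$. Therefore monomials are
examined in the order~$\prec$. By induction, when $g$ is examined, the
monomials accepted so far are exactly the elements of~$C$ preceding~$g$.
By~\eqref{eq:greedy}, one closure test then decides whether $g\in C$.

\begin{lemma}
  \label{lem:tree}
  The canonical spanning set~$C$ has $m$ elements, each of degree at
  most~$d$, and weight~$\omega$. It can be found with at most
  $n\cdot m$ closure tests.
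\end{lemma}

\subsection{The Criterion}
\label{subsec:crit}

Let $R:=\K[\Delta]$ be the quotient of $\K[x_1,\dots,x_n]$ by the ideal
generated by all $x^\sigma$ with $\sigma\notin\Delta$. The monomials
whose support is a face form a vector space basis of~$R$, and the
Hilbert series of~$R$ is $h(z)/(1-z)^d$. For a face~$\sigma$, the
\emph{restriction} $R\to\K[x_v:v\in\sigma]$ sets all other variables to
zero.

We make $R$ an algebra over the polynomial ring $S:=\K[y_1,\dots,y_d]$
by
\[
  y_i\mapsto\sum_{v\in V}\frac{t_v^{\,i-1}}{u_v}\,x_v,
  \qquad\text{where } u_v:=\prod_{w\in V\setminus\{v\}}(t_v-t_w).
\]
For a ridge~$\rho$, expand
$\prod_{w\in\rho}(T-t_w)=\sum_{i=1}^da_iT^{i-1}$ and define the linear
form $\ell_\rho:=\sum_{i=1}^da_iy_i\in S$. Since $a_d=1$, and since the
polynomial determines its roots, the forms of distinct ridges are not
proportional. The image of~$\ell_\rho$ in~$R$ is
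$\sum_vu_v^{-1}\prod_{w\in\rho}(t_v-t_w)\,x_v$. On a facet
$F=\rho\cup\{v\}$, this restricts to $x_v/p_F(v)$.

Hence, for each facet~$F$, the composite map $S\to R\to\K[x_v:v\in F]$
is onto, and so it is an isomorphism of polynomial rings in $d$
variables. Let $\pi_F\colon R\to S$ be the restriction to~$F$, followed
by the inverse of this isomorphism. It is a degree preserving
homomorphism of $S$-algebras with
\[
  \pi_F(x_v)=p_F(v)\,\ell_{F\setminus\{v\}}\quad(v\in F),
  \qquad
  \pi_F(x_v)=0\quad(v\notin F).
\]
Put $\pi:=(\pi_{F_1},\dots,\pi_{F_m})\colon R\to S^m$, and let
$\varepsilon\colon S\to\K$ be the evaluation at $(0,\dots,0,1)$. As
$\varepsilon(\ell_\rho)=1$ for all ridges, we have
\begin{equation}
  \label{eq:eval}
  \varepsilon(\pi(g))=e(g)\qquad\text{for every monomial $g$.}
\end{equation}

The map~$\pi$ is injective, because every face lies in a facet. Thus
$R$ is a finitely generated graded $S$-module of Krull dimension~$d$.
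We use the standard fact that such a module is Cohen--Macaulay if and
only if it is free over~$S$ (see~\cite[Sect.~I.5]{Sta96}).

For $g_1,\dots,g_m\in R$ consider
\[
  D(g_1,\dots,g_m):=\det\bigl(\pi_{F_i}(g_j)\bigr)_{i,j}\in S,
  \qquad\text{and let}\qquad
  Q:=\prod_{\rho}\ell_\rho^{\,c_\rho-1}.
\]
Let $\rho$ be a ridge and $F=\rho\cup\{v\}$ a facet. The map
$S\to R\to\K[x_w:w\in\rho]$ is the isomorphism $S\to\K[x_w:w\in F]$
followed by $x_v\mapsto0$. Its kernel is therefore generated
by~$\ell_\rho$, and it sends $\pi_F(g)$ to the restriction of~$g$
to~$\rho$, which does not depend on~$F$. So the $c_\rho$ rows of the
matrix $(\pi_{F_i}(g_j))$ that belong to facets containing~$\rho$ agree
modulo~$\ell_\rho$. Subtracting one of them from the others shows that
$\ell_\rho^{c_\rho-1}$ divides the determinant. The forms~$\ell_\rho$
are pairwise non-associated primes of~$S$, and we obtain the following.

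\begin{lemma}
  \label{lem:div}
  The polynomial~$Q$ has degree~$\delta$, and it divides
  $D(g_1,\dots,g_m)$ for all $g_1,\dots,g_m\in R$.
\end{lemma}

\begin{lemma}
  \label{lem:crit}
  We have $\omega\geq\delta$, with equality if and only if $\Delta$ is
  Cohen--Macaulay over~$\K$. In this case,
  $h(z)=\sum_{g\in C}z^{\deg g}$.
\end{lemma}

\begin{proof}
  Let $\{g_1,\dots,g_m\}$ be a minimal spanning set of weight~$\omega$,
  for instance~$C$, and put $D_0:=D(g_1,\dots,g_m)$.
  By~\eqref{eq:eval},
  $\varepsilon(D_0)=\det(e(g_1),\dots,e(g_m))\neq0$. So $D_0$ is a
  nonzero homogeneous polynomial of degree~$\omega$, and
  Lemma~\ref{lem:div} gives $\omega\geq\delta$.

  Suppose that $\omega=\delta$. Then $D_0$ is a nonzero scalar multiple
  of~$Q$. Let $g\in R$. By Cramer's rule, we have
  $\pi(g)=\sum_js_j\pi(g_j)$ with
  \[
    s_j=D(g_1,\dots,g_{j-1},g,g_{j+1},\dots,g_m)/D_0.
  \]
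  Lemma~\ref{lem:div} shows that $s_j\in S$. Since $\pi$ is injective
  and $S$-linear, $g=\sum_js_jg_j$. The $g_j$ are linearly independent
  over~$S$, as $D_0\neq0$. Hence they form a basis of~$R$ over~$S$, and
  $\Delta$ is Cohen--Macaulay. Comparing Hilbert series yields
  $h(z)=\sum_jz^{\deg g_j}$.

  Conversely, suppose that $R$ is free over~$S$. Choose a set~$B$ of
  monomials whose classes form a vector space basis of
  $R/(y_1,\dots,y_d)R$. By the graded Nakayama lemma, $B$ is a basis
  of~$R$ over~$S$, and so $h(z)=\sum_{b\in B}z^{\deg b}$.
  By~\eqref{eq:hvalues}, $B$ has $m$ elements, whose degrees add up
  to~$\delta$. Every monomial~$g$ can be written in~$R$ as
  $\sum_{b\in B}s_bb$ with $s_b\in S$, and \eqref{eq:eval} turns this
  into $e(g)=\sum_{b\in B}\varepsilon(s_b)e(b)$. Thus $B$ is a minimal
  spanning set of weight~$\delta$, and $\omega\leq\delta$.
\end{proof}

\subsection{The Analysis}
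\label{subsec:analysis}

Algorithm~\ref{algo:cm} shows the complete procedure.

\begin{algorithm}
\caption{Testing the Cohen--Macaulay property}
\label{algo:cm}
\begin{algorithmic}[1]
  \STATE \textbf{Input:} incidence matrix of~$\Delta$, distinct
    elements $t_1,\dots,t_n\in\K$
  \STATE \textbf{Output:} the $h$-vector if $\Delta$ is
    Cohen--Macaulay over~$\K$, else ``no''
  \STATE\label{line:reject} if $\Delta$ is not pure or $n-d\geq m$,
    return ``no''
  \STATE\label{line:pre} compute $\delta$ and $e(x_1),\dots,e(x_n)$
  \STATE let $G:=\{1\}$, and put $(1,e(1))$ into an empty queue
  \WHILE{the queue is not empty}
    \STATE remove the first pair $(g,e(g))$ from the queue
    \FOR{each child $gx_v$ of $g$, by increasing $v$}
      \STATE\label{line:mult} compute $e(gx_v)$ from $e(g)$ and $e(x_v)$
      \IF{$gx_v\notin\cl(G)$}
        \STATE add $gx_v$ to~$G$ and append $(gx_v,e(gx_v))$ to the queue
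      \ENDIF
    \ENDFOR
  \ENDWHILE
  \STATE if $\sum_{g\in G}\deg g\neq\delta$, return ``no''
  \STATE return the numbers $h_i=\card{\setdef{g\in G}{\deg g=i}}$,
    $i=0,\dots,d$
\end{algorithmic}
\end{algorithm}

\begin{proposition}
  \label{prop:alg}
  Algorithm~\ref{algo:cm} is correct and takes $\order{n\cdot m^3}$
  steps.
\end{proposition}

\begin{proof}
  Step~\ref{line:reject} rejects no Cohen--Macaulay complex. By
  Section~\ref{subsec:tree}, the while-loop ends with $G=C$. The answer
  is then correct by Lemmas~\ref{lem:tree} and~\ref{lem:crit}.

  Steps~\ref{line:reject} and~\ref{line:pre} cost
  $\order{n\cdot m^2}$ steps by Lemma~\ref{lem:clos}. The body of the
  for-loop runs at most $n\cdot m$ times. Each run needs $\order{m}$
  steps for Step~\ref{line:mult} and $\order{m^2}$ steps for the
  closure test and the update of~$G$. Of a monomial~$g$, only $e(g)$,
  the degree, and the largest index have to be stored.
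\end{proof}

It remains to choose the field. In characteristic zero we take $\K=\Q$
and $t_v=v$. Every examined monomial has degree at most $d+1$, so its
vector has integer entries of absolute value at most
$n^{(n-d)(d+1)}\leq n^{n^2}$. Each closure test is a rank computation
for at most $m+1$ such vectors, which takes polynomial
time~\cite[Chap.~3]{Sch86}. In characteristic $p\geq n$ we take
$\K=\F_p$ and again $t_v=v$. If $0<p<n$, we take $\K=\F_q$, where $q$
is the least power of~$p$ with $q\geq n$. Since $q<n^2$, this field can
be constructed by exhaustive search. We have proved our main theorem.

\begin{theorem}
  \label{thm:main}
  Given the vertex-facet incidences of a simplicial complex~$\Delta$ of
  arbitrary dimension and the characteristic of a field~$\K$, one can
  decide in polynomial time whether $\Delta$ is Cohen--Macaulay
  over~$\K$, and if so, compute its $h$-vector and its $f$-vector. For
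  $n$ vertices and $m$ facets, the test takes $\order{n\cdot m^3}$
  steps in any field of that characteristic with at least $n$ elements.
\end{theorem}

In the negative case one can also find a face that
violates~\eqref{eq:reisner}. Start with $\sigma=\varnothing$, and add
vertices to~$\sigma$ as long as this can be done without making
$\lk\sigma$ Cohen--Macaulay. At the end, all faces properly
containing~$\sigma$ satisfy~\eqref{eq:reisner}, and so $\sigma$ does
not. This needs $\order{n\cdot d}$ calls of the algorithm.

\section{Extensions}
\label{sec:ext}

\subsection{All Characteristics at Once}
\label{subsec:Z}

A complex is \emph{Cohen--Macaulay over~$\Z$} if it is Cohen--Macaulay
over every field. To test this, we first apply Theorem~\ref{thm:main}
in characteristic zero and in all characteristics $p<n$. Suppose that
all answers are positive. The choice $t_v=v$ works for~$\Q$ and for all
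remaining primes simultaneously.

Let $L_i\subseteq\Z^m$ be the lattice generated by the vectors $e(g)$
with $\deg g\leq i$. Then $L_{i+1}$ is generated by a basis of~$L_i$
together with its componentwise products with $e(x_1),\dots,e(x_n)$. We
compute the Hermite normal forms of $L_0,\dots,L_{d-1}$ one after the
other by the algorithm of Kannan and Bachem~\cite{KanB79}. The numbers
stay of polynomial size throughout, since the normal form depends only
on the lattice, and each~$L_i$ is generated by vectors with entries
bounded by~$n^{n^2}$.

Let $\gamma_i$ be the product of the invariant factors of a basis
matrix of~$L_i$, obtained from its Smith normal form. For a prime
$p\geq n$, the space~$W_i$ over~$\F_p$ is the image of~$L_i$
modulo~$p$. Its dimension equals the rank of~$L_i$ if $p\nmid\gamma_i$,
and it is smaller otherwise. By~\eqref{eq:omega} and
Lemma~\ref{lem:crit}, $\Delta$ is Cohen--Macaulay over~$\F_p$ if and
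only if $p$ does not divide $\gamma_0\cdots\gamma_{d-1}$. So we remove
all prime factors smaller than~$n$ from this product and check whether
the result is~$1$.

\begin{corollary}
  \label{cor:Z}
  Whether a complex given by its facets is Cohen--Macaulay over~$\Z$
  can be decided in polynomial time.
\end{corollary}

\subsection{Polytopes, Spheres, and Manifolds}
\label{subsec:mani}

The boundary complex of a simplicial polytope is Cohen--Macaulay. Hence
Theorem~\ref{thm:main} gives its $f$-vector in polynomial time from the
incidences alone. Transposing the incidence matrix covers simple
polytopes. For these even the graph suffices as input, since
Friedman's algorithm~\cite{Fri09} recovers the incidences from it in
polynomial time.

A pure complex is a \emph{homology sphere} over~$\K$ if the link of
every face has the homology of a sphere of the same dimension as the
link. It is a (closed) \emph{homology manifold} if the links of all
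vertices are homology spheres. We claim that $\Delta$ is a homology
sphere if and only if it is Cohen--Macaulay, $c_\rho=2$ for all
ridges~$\rho$, and $h_d\neq0$. For a Cohen--Macaulay complex,
\eqref{eq:h} and the Euler--Poincar\'e formula give
$h_d=\dim\widetilde H_{d-1}(\Delta;\K)$, so the conditions are
necessary. For the converse, recall that in a Cohen--Macaulay complex,
and thus in each of its links, any two facets are connected by a
sequence of facets in which consecutive members share a ridge. As
$c_\rho=2$, a top-dimensional cycle of a link is then determined by its
coefficient on any one facet. So the top homology of each link has
dimension at most one. Moreover, a nonzero $(d-1)$-cycle of~$\Delta$ is
nonzero on every facet, and hence it induces a nonzero top-dimensional
cycle in every link. This proves the claim.

The homology of a manifold is accessible as well; this part rests on a
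known inequality rather than on our algorithm. Let $\Delta$ be pure,
and suppose that the links of its vertices are Cohen--Macaulay
over~$\Z$. Every triangulated manifold, with or without boundary, has
this property, and Corollary~\ref{cor:Z} allows us to check it. With
$\beta_i:=\dim\widetilde H_i(\Delta;\K)$ for any field~$\K$, Novik and
Swartz~\cite[Sect.~3]{NovS09} proved that
\[
  h_j\geq\binom dj\sum_{i=0}^j(-1)^{j-i}\beta_{i-1}
  \qquad(0\leq j\leq d).
\]
Summing over~$j$ and using
$\sum_{j=i}^d(-1)^{j-i}\binom dj=\binom{d-1}{i-1}$, we get
\[
  m\geq\sum_{i=0}^{d-1}\binom{d-1}{i}\beta_i.
\]
If $\binom{d-1}{i}>m$, then $\beta_i$ vanishes over every field, and so
$\widetilde H_i(\Delta;\Z)=0$. Otherwise, $\Delta$ has at most $d^2m^2$
faces of each of the cardinalities $i$, $i+1$, and $i+2$. We can then
list these faces and obtain $\widetilde H_i(\Delta;\Z)$ from the Smith
normal forms of two boundary matrices. Finally, the face numbers follow
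from those of the links by
$j\cdot f_{j-1}(\Delta)=\sum_{v}f_{j-2}(\lk\{v\})$.

\begin{corollary}
  \label{cor:mani}
  Homology spheres and homology manifolds over a given field can be
  recognized from their facets in polynomial time. The $f$-vector and
  all integral homology groups of a triangulated manifold of arbitrary
  dimension can be computed from its facets in polynomial time.
\end{corollary}

\subsection{Relative and Non-Pure Complexes}
\label{subsec:rel}

Let $\Delta$ be pure. A \emph{filter} is a set $\Phi\subseteq\Delta$
that contains all facets and, with any face, all larger faces. In other
words, $\Phi$ is a relative complex. The monomials with support
in~$\Phi$ span an ideal $\K[\Phi]$ of~$R$, and $\Phi$ is called
Cohen--Macaulay if this ideal is a Cohen--Macaulay module, i.e., free
over~$S$. For $\sigma\in\Delta$ the set
\[
  \Phi_\sigma:=\setdef{\tau\in\lk\sigma}{\tau\cup\sigma\in\Phi}
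\]
is a filter of $\lk\sigma$. If $\Phi$ is Cohen--Macaulay, then so
is~$\Phi_\sigma$, because inverting $x^\sigma$ turns $\K[\Phi]$ into
$\K[\Phi_\sigma]\otimes\K[x_v^{\pm1}:v\in\sigma]$. For a
facet~$\sigma$, the filter $\Phi_\sigma=\{\varnothing\}$ is trivially
Cohen--Macaulay.

The criterion carries over as follows. Let $\omega(\Phi)$ be the
smallest weight of a minimal spanning set contained in~$\K[\Phi]$; such
sets exist, since $x^F\in\K[\Phi]$ for all facets~$F$. Let $r(\Phi)$ be
the number of ridges in~$\Phi$, and put
\[
  \delta(\Phi):=d\cdot m-r(\Phi),\qquad
  Q_\Phi:=Q\cdot\prod_{\text{ridges }\rho\notin\Phi}\ell_\rho,
\]
so that $\deg Q_\Phi=\delta(\Phi)$. Every element of~$\K[\Phi]$
restricts to zero on a ridge $\rho\notin\Phi$. For
$g_1,\dots,g_m\in\K[\Phi]$, all $c_\rho$ rows of $(\pi_{F_i}(g_j))$
with $\rho\subseteq F_i$ are therefore divisible by~$\ell_\rho$. Hence
$Q_\Phi$ divides $D(g_1,\dots,g_m)$. Furthermore, the Hilbert series
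of~$\K[\Phi]$ is $h_\Phi(z)/(1-z)^d$, where $h_\Phi$ is the sum
in~\eqref{eq:h} taken over $\sigma\in\Phi$. It satisfies $h_\Phi(1)=m$
and $h_\Phi'(1)=\delta(\Phi)$. The proof of Lemma~\ref{lem:crit} now
applies with $\K[\Phi]$, $Q_\Phi$, and~$h_\Phi$ in place of $R$, $Q$,
and~$h$. It shows that $\Phi$ is Cohen--Macaulay if and only if
$\omega(\Phi)=\delta(\Phi)$. In this case $\K[\Phi]$ has an $S$-basis
of $m$ monomials whose determinant~$D$ is a nonzero scalar multiple
of~$Q_\Phi$.

\begin{lemma}
  \label{lem:filter}
  Let $\Phi$ be a filter of a pure complex with $m$ facets.
  \begin{enumerate}
  \item[(a)] Given a list~$\mathcal{G}$ of faces that generates~$\Phi$,
    one can decide in polynomial time whether $\Phi$ is
    Cohen--Macaulay.
  \item[(b)] If $\Phi$ is Cohen--Macaulay, then it has at most $m$
    minimal elements.
  \item[(c)] If a Cohen--Macaulay filter $\Psi\subseteq\Phi$ contains
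    all ridges that lie in~$\Phi$, then $\Psi=\Phi$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a) Define $W_i$ as before, using only monomials in~$\K[\Phi]$, and
  let $W_{-1}:=\{0\}$. As in~\eqref{eq:omega}, the greedy choice shows
  that $\omega(\Phi)=\sum_{i=0}^{d-1}(m-\dim W_i)$. A monomial of
  degree $i+1$ in~$\K[\Phi]$ either equals $x^\sigma$ for some
  $\sigma\in\mathcal{G}$, or it is the product of a variable and a
  monomial of degree~$i$ in~$\K[\Phi]$. Suppose we know a set
  $B\subseteq\K[\Phi]$ of monomials of degree at most~$i$ that is mapped
  to a basis of~$W_i$. Then $W_{i+1}$ is spanned by the vectors of the
  monomials $b$ and~$x_vb$ with $b\in B$, $v\in V$, and of the
  monomials~$x^\sigma$ with $\sigma\in\mathcal{G}$, $\card\sigma=i+1$.
  From these we select the next set~$B$. All monomials involved have
  degree at most~$d$, so the size bounds of
  Section~\ref{subsec:analysis} apply.

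  (b) The ideal $\K[\Phi]$ is generated by $m$ monomials. If $\sigma$
  is minimal in~$\Phi$, then one of them divides~$x^\sigma$, and hence
  equals~$x^\sigma$.

  (c) We have $Q_\Psi=Q_\Phi$. Take an $S$-basis $g_1,\dots,g_m$
  of~$\K[\Psi]$ whose determinant is a scalar multiple of~$Q_\Psi$. For
  every $g\in\K[\Phi]$, the coefficients~$s_j$ in the proof of
  Lemma~\ref{lem:crit} then lie in~$S$, and so $g\in\K[\Psi]$.
\end{proof}

In our applications no generators of~$\Phi$ are known. We can only test
whether a given face belongs to~$\Phi$. This suffices to shrink any
member of~$\Phi$ to a minimal one, by removing vertices as long as
possible. Part~(c) then leads us to the minimal elements that are still
missing.

\begin{proposition}
  \label{prop:oracle}
  Given the facets of a pure complex and a polynomial time membership
  test for a filter~$\Phi$, one can decide in polynomial time whether
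  $\Phi$ is Cohen--Macaulay, and if so, list its minimal elements.
\end{proposition}

\begin{proof}
  Shrink every facet, and every ridge in~$\Phi$, to a minimal element
  of~$\Phi$, and collect the results in a set~$\mathcal{G}$. Throughout,
  $\Psi\subseteq\Phi$ denotes the filter generated by~$\mathcal{G}$. It
  has the same ridges as~$\Phi$. For $\sigma\in\Delta$, the
  filter~$\Psi_\sigma$ is generated by the sets $\tau\setminus\sigma$
  with $\tau\in\mathcal{G}$ and $\tau\cup\sigma\in\Delta$, so it can be
  tested by Lemma~\ref{lem:filter}(a). We repeat the following round.

  If $\card{\mathcal{G}}>m$, then $\Phi$ is not Cohen--Macaulay
  by~(b), and we stop. If $\Psi$ is Cohen--Macaulay, then $\Psi=\Phi$
  by~(c), and we stop and return~$\mathcal{G}$. Otherwise, starting
  from the empty face and adding one vertex at a time, we find a
  face~$\sigma$ such that $\Psi_\sigma$ is not Cohen--Macaulay, while
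  $\Psi_{\sigma\cup\{v\}}$ is Cohen--Macaulay for every vertex~$v$ of
  $\lk\sigma$. Applying~(c) in the link of $\sigma\cup\{v\}$ gives
  $\Psi_{\sigma\cup\{v\}}=\Phi_{\sigma\cup\{v\}}$ for all these~$v$
  (this is trivial if $\sigma\cup\{v\}$ is a facet). Thus $\Psi$
  and~$\Phi$ contain the same proper supersets of~$\sigma$.

  If $\sigma\notin\Phi\setminus\Psi$, it follows that
  $\Phi_\sigma=\Psi_\sigma$. Then $\Phi$ is not Cohen--Macaulay, and we
  stop. If $\sigma\in\Phi\setminus\Psi$, we shrink $\sigma$ to a minimal
  element of~$\Phi$ and add it to~$\mathcal{G}$. It is new, because
  $\sigma\notin\Psi$. Hence there are at most $m+1$ rounds.
\end{proof}

Now let $\Delta$ be an arbitrary complex. For each cardinality~$i$ that
occurs among the facets, let $\Delta_i$ be generated by the facets of
cardinality~$i$. Let $\Phi^{(i)}$ consist of the faces of~$\Delta_i$
that lie in no facet of~$\Delta$ of larger cardinality. This is a
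filter of~$\Delta_i$ with an obvious membership test. The
complex~$\Delta$ is \emph{sequentially Cohen--Macaulay} if and only if
all $\Phi^{(i)}$ are Cohen--Macaulay~\cite[Sect.~III.2]{Sta96}.

\begin{corollary}
  \label{cor:seq}
  Whether a complex given by its facets is sequentially
  Cohen--Macaulay over a given field can be decided in polynomial time.
\end{corollary}

\subsection{Minimal Non-Faces}
\label{subsec:nonfaces}

Let $\Delta$ be Cohen--Macaulay over~$\K$, and fix a vertex~$v$. If $v$
lies in all facets, then it lies in no minimal non-face. Otherwise,
\[
  \Phi:=\setdef{\tau\in\Delta}{\tau\cup\{v\}\notin\Delta}
\]
is a filter of the complex generated by the facets that avoid~$v$. The
minimal non-faces containing~$v$ are exactly the sets $\tau\cup\{v\}$
with $\tau$ minimal in~$\Phi$.

The complex $\Delta\setminus\Phi$ is the cone with apex~$v$ over
$\lk\{v\}$, so it is Cohen--Macaulay with facets of cardinality~$d$. In
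the exact sequence
\[
  0\longrightarrow\K[\Phi]\longrightarrow\K[\Delta]
  \longrightarrow\K[\Delta\setminus\Phi]\longrightarrow0,
\]
the last two modules are therefore free over~$S$. The sequence splits
over~$S$, and so $\K[\Phi]$ is free as well. We may thus apply
Proposition~\ref{prop:oracle} and Lemma~\ref{lem:filter}(b) once for
each vertex.

\begin{corollary}
  \label{cor:nonfaces}
  The at most $n\cdot m$ minimal non-faces of a complex that is
  Cohen--Macaulay over a given field can be computed from its facets in
  polynomial time.
\end{corollary}

\subsection{Monomial Ideals}
\label{subsec:ideals}

Let $I\subseteq\K[x_1,\dots,x_n]$ be a squarefree monomial ideal with
minimal generators $x^{\sigma_1},\dots,x^{\sigma_m}$, where $m\geq2$.
Let $\Delta$ be the complex whose facets are the sets
$\{1,\dots,n\}\setminus\sigma_j$. Eagon and Reiner~\cite{EagR98} proved
that $I$ has a linear resolution if and only if $\Delta$ is
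Cohen--Macaulay over~$\K$. Herzog and Hibi~\cite{HerH99} proved that
$I$ is componentwise linear if and only if $\Delta$ is sequentially
Cohen--Macaulay over~$\K$. Theorem~\ref{thm:main} and
Corollary~\ref{cor:seq} thus decide both properties.

An arbitrary monomial ideal is made squarefree by polarization, which
preserves the graded Betti numbers. Since exponents may be given in
binary, we have to bound them first. We divide the $m$ minimal
generators by their greatest common divisor; this only shifts the
resolution. Join two generators $g$ and~$g'$ by an edge if $x_vg=x_wg'$
for some $v$ and~$w$. If the resolution is linear, then the relations
given by these edges generate all first syzygies. In that case the
graph is connected. Otherwise, the part of any syzygy belonging to one
component would again be a syzygy, which fails for the Koszul relation
between generators from different components. Along an edge each
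exponent changes by at most one, and each variable is missing from some
generator. Hence we can reject~$I$ if some exponent exceeds $m-1$. If
none does, then the polarization has at most $n\cdot m$ variables.

\begin{corollary}
  \label{cor:ideals}
  Given the generators of a monomial ideal and the characteristic of
  the field, one can decide in polynomial time whether the ideal has a
  linear resolution. For squarefree monomial ideals, the same holds for
  componentwise linearity.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{AdaS16}
M.~Adamaszek and J.~Stacho, \emph{Complexity of simplicial homology and
independence complexes of chordal graphs}, Comput. Geom. 57 (2016),
8--18.

\bibitem{BilR92}
L.~J. Billera and L.~L. Rose, \emph{Modules of piecewise polynomials
and their freeness}, Math. Z. 209 (1992), 485--497.

\bibitem{BorCEHIK00}
E.~Boros, Y.~Crama, O.~Ekin, P.~L. Hammer, T.~Ibaraki, and A.~Kogan,
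\emph{Boolean normal forms, shellability, and reliability
computations}, SIAM J. Discrete Math. 13 (2000), 212--226.

\bibitem{DalH16}
N.~S. Daleo and J.~D. Hauenstein, \emph{Numerically deciding the
arithmetically Cohen--Macaulayness of a projective scheme},
J. Symbolic Comput. 72 (2016), 128--146.

\bibitem{EagR98}
J.~A. Eagon and V.~Reiner, \emph{Resolutions of Stanley--Reisner rings
and Alexander duality}, J. Pure Appl. Algebra 130 (1998), 265--275.

\bibitem{ElbGR26}
K.~Elbassioni, R.~Gajjala, and S.~Ray, \emph{Monotone Boolean duality
testing in $N^{O(\sqrt{\log N/\log\log N})}$ time}, arXiv:2612.11633,
2026.

\bibitem{Fri09}
E.~J. Friedman, \emph{Finding a simple polytope from its graph in
polynomial time}, Discrete Comput. Geom. 41 (2009), 249--256.

\bibitem{Fro90}
R.~Fr\"oberg, \emph{On Stanley--Reisner rings}, in: Topics in Algebra,
Banach Center Publ. 26, Part~2, 1990, 57--70.

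\bibitem{Gar80}
A.~M. Garsia, \emph{Combinatorial methods in the theory of
Cohen--Macaulay rings}, Adv. Math. 38 (1980), 229--266.

\bibitem{GoaPPTW19}
X.~Goaoc, P.~Pat\'ak, Z.~Pat\'akov\'a, M.~Tancer, and U.~Wagner,
\emph{Shellability is NP-complete}, J. ACM 66 (2019), Article~21.

\bibitem{HerH99}
J.~Herzog and T.~Hibi, \emph{Componentwise linear ideals}, Nagoya
Math. J. 153 (1999), 141--153.

\bibitem{HerM20}
J.~Herzog and S.~Moradi, \emph{Systems of parameters and the
Cohen--Macaulay property}, arXiv:2006.16549, 2020.

\bibitem{KaiP02}
V.~Kaibel and M.~E. Pfetsch, \emph{Computing the face lattice of a
polytope from its vertex-facet incidences}, Comput. Geom. 23 (2002),
281--290.

\bibitem{KaiP03}
V.~Kaibel and M.~E. Pfetsch, \emph{Some algorithmic problems in
polytope theory}, in: Algebra, Geometry, and Software Systems,
Springer, 2003, 23--47; arXiv:math/0202204.

\bibitem{KanB79}
R.~Kannan and A.~Bachem, \emph{Polynomial algorithms for computing the
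Smith and Hermite normal forms of an integer matrix}, SIAM J. Comput. 8
(1979), 499--507.

\bibitem{KobKW26}
Y.~Kobayashi, K.~Kurita, and K.~Wasa, \emph{An ETH-based
quasipolynomial lower bound for Dualization}, arXiv:2610.11473, 2026.

\bibitem{MolB82}
H.~M. M\"oller and B.~Buchberger, \emph{The construction of
multivariate polynomials with preassigned zeros}, in: EUROCAM~'82,
Lecture Notes in Comput. Sci. 144, Springer, 1982, 24--31.

\bibitem{NovS09}
I.~Novik and E.~Swartz, \emph{Socles of Buchsbaum modules, complexes
and posets}, Adv. Math. 222 (2009), 2059--2084; arXiv:0711.0783.

\bibitem{Rei76}
G.~A. Reisner, \emph{Cohen--Macaulay quotients of polynomial rings},
Adv. Math. 21 (1976), 30--49.

\bibitem{RouS13}
B.~H. Roune and E.~S\'aenz-de-Cabez\'on, \emph{Complexity and
algorithms for Euler characteristic of simplicial complexes},
J. Symbolic Comput. 50 (2013), 170--196.

\bibitem{Sai80}
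K.~Saito, \emph{Theory of logarithmic differential forms and
logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27
(1980), 265--291.

\bibitem{Sch86}
A.~Schrijver, \emph{Theory of Linear and Integer Programming}, Wiley,
1986.

\bibitem{Sta96}
R.~P. Stanley, \emph{Combinatorics and Commutative Algebra}, 2nd ed.,
Birkh\"auser, 1996.

\bibitem{Woo26}
R.~Woodroofe, \emph{Partitionability is NP-complete},
arXiv:2610.27083, 2026.

\end{thebibliography}

\end{document}
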